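\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Quaternionic-K\"ahler fillings]{Quaternionic-K\"ahler fillings of compact quaternionic contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Biquard and Duchemin, a real analytic quaternionic contact structure, integrable if the dimension is $7$, is the conformal infinity of a quaternionic-K\"ahler metric on a collar. We solve the global problem: on any compact connected manifold, such a structure is the conformal infinity of a unique complete quaternionic-K\"ahler space. This space has finite volume outside the collar, satisfies a synthetic lower Ricci bound, and is smooth outside a closed set of codimension at least $4$. Singularities of codimension $4$ do occur. No assumption is made on the curvature or the topology of the boundary. The proof goes through a Hartogs theorem for quaternionic-K\"ahler metrics of negative scalar curvature: in dimension at least $8$, every strictly convex hole can be filled.
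\end{abstract}

\maketitle

\section{Introduction}

We consider the global boundary problem for quaternionic-K\"ahler metrics, which asks for a complete metric with prescribed structure at infinity. The model is the quaternionic hyperbolic metric on the ball $B^{4m}$, $m\geq 2$. It induces on the boundary sphere a distribution of codimension $3$, of the following kind \cite{Biq00}.

\begin{defi}
A quaternionic contact structure on a manifold $N^{4m-1}$ is a distribution $H$, locally the kernel of three $1$-forms $\eta_i$, such that $d\eta_i|_H=g_H(I_i\cdot,\cdot)$ for a metric $g_H$ and a quaternionic structure $(I_1,I_2,I_3)$ on $H$. It is integrable if there are vector fields $R_i$ with $\eta_j(R_i)=\delta_{ij}$ and $i_{R_i}d\eta_j|_H=-i_{R_j}d\eta_i|_H$. It is the conformal infinity of a metric $g$ on a collar $N\times\,]0,a[$ if
\begin{equation}\label{model}
g\sim \frac1{\rho^2}\,(d\rho^2+\eta_1^2+\eta_2^2+\eta_3^2)+\frac1\rho\, g_H\qquad\mbox{as }\rho\to0 .
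\end{equation}
\end{defi}

The local problem is solved. A real analytic integrable structure is the conformal infinity of a unique germ of quaternionic-K\"ahler metric such that $\rho^2g$ is analytic up to $N$. This is due to Biquard \cite{Biq00} in dimension at least $11$, where integrability is automatic, and to Duchemin \cite{Duc06} in dimension $7$, where he also proved it necessary. We call this germ the \emph{collar} of $(N,H)$.

Much less is known about complete metrics. LeBrun \cite{LeB91} constructed an infinite dimensional family of them on the ball, and by \cite{Biq02,Duc06} every integrable structure close to the standard sphere has a complete filling. Apart from these perturbative results, we know only of explicit constructions, such as \cite{Gal91,CRT21}.

A general theorem has to allow singularities and cusps, as three examples show.
\begin{itemize}
\item If $N$ is $3$-Sasakian, its collar is part of the metric
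$$ds^2+\sinh^2\! s\; g_H+\sinh^2\! s\,\cosh^2\! s\;(\eta_1^2+\eta_2^2+\eta_3^2)$$
of Swann \cite{Swa91}. The curvature blows up at $s=0$ unless $N$ is locally a round sphere.
\item If $N$ is a compact quotient of the quaternionic Heisenberg group, the collar is part of a cusp.
\item Let $\Gamma\subset Sp(m-1,1)$ be a torsion free cocompact lattice. The quotient of $B^{4m}$ by $\Gamma\times\{\pm1\}\subset Sp(m-1,1)\times Sp(1)$ has a smooth compact boundary and a singular set of codimension $4$.
\end{itemize}

\begin{defi}\label{space}
A complete quaternionic-K\"ahler space is the metric completion $\Mb$ of a connected quaternionic-K\"ahler orbifold $M$ such that, in every bounded subset of $M$, the points at distance less than $\eps$ from $\Mb\setminus M$ have volume $o(\eps^2)$. It has conformal infinity $(N,H)$ if $M$ contains the collar of $(N,H)$.
\end{defi}

The volume condition is what we need for uniqueness. The spaces that we construct have better properties.

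\begin{thm}\label{thm1}
Let $H$ be a real analytic quaternionic contact structure on a compact connected manifold $N^{4m-1}$, $m\geq2$, integrable if $m=2$. Then $(N,H)$ is the conformal infinity of a unique complete quaternionic-K\"ahler space $\Mb$. Moreover:
\begin{itemize}
\item[(i)] the complement of the collar has finite volume and square integrable curvature;
\item[(ii)] $\Mb$ is a smooth quaternionic-K\"ahler manifold outside a closed set of Hausdorff dimension at most $4m-4$;
\item[(iii)] if $Ric=-\Lambda g$ on $M$, then $\Mb$ with its $4m$-dimensional Hausdorff measure is an $RCD(-\Lambda,4m)$ space.
\end{itemize}
\end{thm}

The bound in (ii) is sharp by the third example. By uniqueness, $\Mb$ is smooth whenever a smooth complete filling exists. The analyticity of $H$ serves only to produce the collar: Theorem \ref{thm1} is a consequence of the following statement, which does not refer to infinity.

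\begin{thm}\label{thm2}
Let $U$ be a closed connected domain in a quaternionic-K\"ahler manifold of dimension $4m\geq8$ and negative scalar curvature. Assume that $U$ is complete as a metric space, and that its boundary is smooth, compact, connected and strictly concave. Then $U$ is a domain in a complete quaternionic-K\"ahler space $\Mb$ which satisfies (ii) and (iii), and $M\setminus U$ has finite volume and square integrable curvature. If $U$ has infinite volume, any complete quaternionic-K\"ahler space containing $U$ as a domain is isometric to $\Mb$ by a map which is the identity on $U$.
\end{thm}

This is a quaternionic counterpart of the theorem of Rossi \cite{Ros65} and Andreotti--Siu \cite{AS70}, which fills a strictly pseudoconcave end of complex dimension at least $3$ by a singular space. Their method rests on holomorphic functions. It is not available here, since a twistor space is covered by rational curves with positive normal bundle, and its holomorphic functions are constant.

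We take instead the maximal analytic continuation of the metric, and prove that its boundary is small. There are two steps. First, this boundary is pseudoconvex in a quaternionic sense, up to an error coming from the points where the curvature blows up. Second, a Bochner formula forbids a large pseudoconvex boundary other than the one we started from. The steps fit together because the error is controlled by the Yang--Mills stress tensor of the Weyl curvature. This tensor is nonnegative and divergence free, so it can be absorbed in the operator to which the Bochner formula is applied.

Several ingredients have classical models. The first step is a version of Oka's lemma; see \cite{Ele75} for the K\"ahler case. The Bochner formula is of the type found by Corlette \cite{Cor92}. Kong, Li and Zhou \cite{KLZ08} used such a formula, and a quaternionic comparison theorem, to count the ends of complete manifolds, and a K\"ahler argument with boundary is in \cite{GR70}. Our local extension theorem uses analytic sets in Banach spaces in the spirit of \cite{Iva12}; compare the theorem of Catlin \cite{Cat94} for Levi forms with three eigenvalues of one sign. The passage from gradient bounds to the $RCD$ condition follows the scheme of \cite{Hon18,HS25}.

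Section 2 contains the curvature identities and the Bochner formula, and section 3 the local extension theorem. The filling is defined in section 4 and its pseudoconvexity is proved in section 5. In section 6 we estimate its volume and its singular set. Section 7 deals with uniqueness and ends the proofs.

\section{Curvature and quaternionic lines}

\subsection{Notations}
Let $(M^{4m},g)$ be quaternionic-K\"ahler, $m\geq 2$, with quaternionic structure $Q$ locally spanned by $I_1,I_2,I_3$, and put $I_0=Id$. We write $R_{X,Y}=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Delta=\tr\nabla^2$. From now on the metric is scaled so that $\Lambda=4(m+2)$. Being Einstein, it is real analytic. One has $R=R_0+W$, where $R_0$ is the parallel curvature tensor of the quaternionic hyperbolic space, with sectional curvatures in $[-4,-1]$. If $TM\otimes\CC=\mathbf E\otimes\mathbf H$, then $W$ is a section of $S^4\mathbf E$, and the second Bianchi identity says that $\nabla W$ is a section of $S^5\mathbf E\otimes\mathbf H$; see \cite{Sal82,Bes87}.

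A \emph{line} is a subspace $A=\HH e\subset T_xM$, with orthonormal basis $e_a=I_ae$, $0\leq a\leq3$. We denote by $X_A$ the projection of $X$ on $A$, by $\nabla_A$ the derivative in the directions of $A$, and we put $\Delta_A=\sum_a\nabla^2_{e_a,e_a}$. The tensor $\sum e_a\otimes e_a$ is skew in its two $\mathbf E$ indices, so its contractions with $W$ and $\nabla W$ vanish. Hence
\begin{equation}\label{contr}
\sum_a R_{e_a,X}e_a=4X+8X_A,\qquad \sum_a(\nabla_{e_a}W)_{e_a,X}=0 .
\end{equation}

\subsection{Derivatives of the curvature}
For $j\geq1$, let $n_j=n_j(A)$ be the norm of the part of $\nabla^jW$ which has at least one argument in $A$. We define $n_0$ in the same way, but add $1$ to it.

\begin{lm}\label{deriv}
With constants depending only on $m$ and $j$,
\begin{align}
|\Delta_A\nabla^jW+4(j+2)\nabla^jW|&\leq C\sum_{i=0}^j n_i\,n_{j-i} &&(j\geq0),\label{d1}\\
n_j&\leq C|\nabla_A\nabla^{j-1}W|+C\sum_{i=0}^{j-2}n_i\,|\nabla^{j-2-i}W| &&(j\geq1).\label{d2}
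\end{align}
\end{lm}

\begin{proof}
View $W$ as a $2$-form with values in a bundle. The Bianchi identity and the second formula of (\ref{contr}) give
$$(\Delta_AW)(X,Y)=\sum_a(R_{e_a,X}W)(e_a,Y)-(R_{e_a,Y}W)(e_a,X).$$
By (\ref{contr}), the action of the curvature on the argument $e_a$ contributes $-8W(X,Y)$ and terms containing $X_A$ or $Y_A$. So the following holds for $j=0$: the tensor $\Delta_A\nabla^jW+4(j+2)\nabla^jW$ is a universal sum of contractions of tensors
$$\sum_a\nabla^iR(..e_a..)\otimes\nabla^{j-i}W(..e_a..)\quad\mbox{and}\quad\sum_ae_a\otimes\nabla^jW(..e_a..).$$
This form is preserved when we differentiate along a curve with $A$ parallel. For any tensor $\Phi$, the Ricci identity and (\ref{contr}) give
$$(\Delta_A\nabla\Phi)(X)=\nabla_X\Delta_A\Phi+2\sum_aR_{e_a,X}\nabla_{e_a}\Phi-4\nabla_X\Phi-8\nabla_{X_A}\Phi .$$
The assertion follows for all $j$ by induction, and implies (\ref{d1}).

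For (\ref{d2}), the symmetry of $\nabla W$ in its five $\mathbf E$ indices lets us move an argument lying in $A$ from $W$ to the innermost derivative. We then move it to the outermost place. Each transposition produces terms $\nabla^iR(..e_a..)\otimes\nabla^{j-2-i}W$.
\end{proof}

\subsection{An integral formula}
For a symmetric $2$-tensor $B$, put
$$B^h=\frac14\sum_aB(I_a\cdot,I_a\cdot),\qquad T(B)=(\tr B)\,g-4B^h,\qquad\sigma(B,B')=\langle T(B),B'\rangle .$$
If $\nu$ is a unit vector, $T(B)(\nu,\nu)$ is the trace of $B$ on $(\HH\nu)^\perp$. The form $\sigma$ is symmetric, and nonpositive on trace free tensors. Therefore
\begin{equation}\label{CS}
\sigma(B,B)\,\sigma(\Theta,\Theta)\leq\sigma(\Theta,B)^2\qquad\mbox{whenever }\sigma(\Theta,\Theta)>0 .
\end{equation}

Let $\check W_{ij}=W_{iabc}W_{jabc}$. This tensor is nonnegative, $\check W^h=\check W$, and $\dv\check W=\frac14d|W|^2$ by the Bianchi identity. So the stress tensor $T(\check W)$ is nonnegative and divergence free. For a constant $c\geq0$ we put
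$$\Theta_c=\frac{g}{4(m-1)}+c\,\check W,\qquad T_c=T(\Theta_c)=g+c\,T(\check W),\qquad\omega_c=\sigma(\Theta_c,\Theta_c).$$
Then $\dv T_c=0$, $T_c\geq g$ and $\omega_c\geq\tr\Theta_c\geq1+c|W|^2$.

\begin{lm}\label{reilly}
Let $\Omega$ be a compact domain with smooth boundary and outer normal $\nu$, and let $\mathcal H$ be the trace of $\nabla\nu$ on $(\HH\nu)^\perp$. If $f$ is smooth on $\Omega$ and locally constant on $\partial\Omega$, then
$$8(m-1)\int_\Omega|\nabla f|^2+\int_{\partial\Omega}\mathcal H\,|\nabla f|^2\leq\int_\Omega\frac{(\dv T_c\nabla f)^2}{\omega_c}\,.$$
\end{lm}

\begin{proof}
Let $B=\nabla^2f$. We have $\dv B=d\Delta f-4(m+2)df$. At a point where $\nabla I_a=0$, and for $a\geq1$,
$$\dv\big(B(I_a\cdot,I_a\cdot)\big)(Y)=\frac12\sum_i\langle R_{X_i,I_aX_i}\nabla f,I_aY\rangle=4m\,df(Y),$$
where $(X_i)$ is an orthonormal basis; only $R_0$ contributes. Thus $\dv T(B)=-8(m-1)df$, and
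$$\dv(T(B)\nabla f)=\sigma(B,B)-8(m-1)|\nabla f|^2 .$$
On the boundary, $T(B)(\nabla f,\nu)=\mathcal H|\nabla f|^2$. We integrate and use (\ref{CS}), with $\sigma(\Theta_c,B)=\dv T_c\nabla f$.
\end{proof}

\section{Extension across a concave boundary}

\subsection{Twistor space}
Let $\pi:\mathcal Z\to M$ be the bundle of complex structures $I\in Q$. It is a complex manifold of dimension $2m+1$, the fibres are rational curves with normal bundle $\mathcal O(1)^{2m}$, the horizontal distribution is a holomorphic contact structure, and $I\mapsto-I$ is a real structure \cite{Sal82}. Conversely, such data give back a metric on the space of real curves transverse to the contact structure \cite{LeB89}.

\begin{lm}\label{levi}
Let $\tau$ be a function on $M$ with $d\tau\neq0$. At $I\in\mathcal Z$, the signature of the Levi form of $\tau\circ\pi$ on the complex tangent space of its level set is $(1,1)$ plus the signature of the Hermitian form $\nabla^2\tau(X,X)+\nabla^2\tau(IX,IX)$ on $(\HH\nabla\tau)^\perp$.
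\end{lm}

\begin{proof}
Differentiating $d^c\tau=-d\tau\circ I$, we find that the complex Hessian on a vector with horizontal part $X$ and vertical part $\dot I$ is
$$\nabla^2\tau(X,X)+\nabla^2\tau(IX,IX)+2\,d\tau(I\dot IX).$$
In the complex tangent space, the vertical line is isotropic, and its orthogonal is the hyperplane spanned by itself and $(\HH\nabla\tau)^\perp$.
\end{proof}

An \emph{instanton} is a closed complex $2$-form on $M$ which has type $(1,1)$ for every $I$. Such a form is harmonic, hence analytic. We recall the abelian Ward correspondence, cf.\ \cite{Sal86}.

\begin{lm}\label{ward}
Every class in $H^{0,1}(\mathcal Z)$ has a representative $(\pi^*\xi)^{0,1}$, where $\xi$ is a complex $1$-form on $M$, unique up to an exact form. The form $(\pi^*\xi)^{0,1}$ is $\bar\partial$-closed if and only if $d\xi$ is an instanton.
\end{lm}

\begin{proof}
Since $H^1(\mathbb P^1,\mathcal O)=0$, the class has a representative which vanishes on the fibres, unique up to $\bar\partial$ of a function on $M$. Along the fibre over $x$ it is a holomorphic section of $\Lambda^{0,1}_IT^*_xM\simeq\mathcal O(1)^{2m}$, so it comes from a unique complex covector. Finally $\bar\partial(\pi^*\xi)^{0,1}$ is, at $I$, the $(0,2)$ part of $d\xi$, which is also its $(2,0)$ part for $-I$.
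\end{proof}

We will use two classical results.
\begin{itemize}
\item[(AG)] \cite[Th\'eor\`eme 10]{AG62} Let $\psi$ be smooth near a point $x$ of a complex manifold, and $Y=\{\psi>\psi(x)\}$. If the complex Hessian of $\psi$ has two positive eigenvalues, $x$ has arbitrarily small neighbourhoods $D$ for which $\mathcal O(D)\to\mathcal O(D\cap Y)$ is bijective. If it has three, one has also $H^1(D\cap Y,\mathcal O)=0$. Across a hypersurface whose Levi form has a positive eigenvalue, the extension of functions is Levi's theorem, and $C^2$ regularity is enough.
\item[(H)] \cite{Hor65,FK72} Let $D$ be a smooth relatively compact domain in a complex $n$-manifold, whose Levi form has at each point at least $n-2$ positive or at least $3$ negative eigenvalues. Then the $L^2$ Dolbeault group $H^{0,2}(D)$ has finite dimension.
\end{itemize}

\subsection{Holomorphic coordinates at a concave point}

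\begin{prop}\label{chart}
For each $n$ there is an integer $\ell$ with the following property. Let $J$ be an integrable almost complex structure on a manifold with boundary $\{\tau\geq0\}$ of complex dimension $n$. Assume that $J$ and the defining function $\tau$ are smooth in the interior and $C^\ell$ up to the boundary. If the Levi form of $\tau$ has two positive eigenvalues at a boundary point, then near this point there is a holomorphic chart which is a $C^3$ embedding up to the boundary.
\end{prop}

\begin{proof}
By integrability there are coordinates $(z,w)\in\CC^2\times\CC^{n-2}$ in which $J$ differs from the standard structure by $O(|z|^2+|w|^2)$, and
$$\tau=\re w_1+|z|^2+O(|w|^2+|w||z|+|z|^3).$$
Pull back $J$ and $\tau/\eps$ by $(z,w)\mapsto(\sqrt\eps z,\eps w)$. As $\eps\to0$, they converge in $C^\ell$ on compact sets to the standard structure and to $\tau_0=\re w_1+|z|^2$. We keep the names $J$ and $\tau$ and take $\eps$ small.

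\emph{Step 1: coordinates on a shell.} Put $\|z\|=\max|z_i|$, $w^0=(1,0,\dots,0)$ and
$$K_0=\{\|z\|\leq5,\ w=w^0\},\qquad K_i=\{|z_i|\geq2,\ \|z\|\leq5,\ |w|\leq2\}\quad(i=1,2).$$
These sets have strictly pseudoconvex neighbourhoods which are relatively compact in $\{\tau_0>0\}$. On them we correct the coordinates $(z,w)$ by H\"ormander's $L^2$ estimate \cite{Hor65}. By interior regularity, we get $J$-holomorphic charts $\phi_i$ on fixed neighbourhoods of $K_i$, which tend to the identity in $C^1$. The maps $\phi_{ij}=\phi_i\phi_j^{-1}$ are holomorphic and tend to the identity on fixed neighbourhoods of $K_i\cap K_j$.

Let $\mathcal B$ be the Banach space of $\CC^n$-valued Laurent series which converge normally on $\{2\leq|z_1|,|z_2|\leq5\}$. It splits as $\mathcal B^{++}\oplus\mathcal B^{-+}\oplus\mathcal B^{+-}\oplus\mathcal B^{--}$ according to whether the exponents of $z_1$ and $z_2$ are nonnegative or negative. Let $u_w\in\mathcal B^{++}$ be the map $z\mapsto(z,w)$. Scalar series form a Banach algebra. So, by Taylor expansion, composition on the left with $\phi_{21}$ is holomorphic on a fixed neighbourhood of $\{u_w,\ |w|\leq2\}$ in $\mathcal B$, and tends to the identity. The same holds for $\phi_{10}$ and $\phi_{20}$ near $u_{w^0}$.

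For $u$ in a fixed convex neighbourhood $\mathcal U$ of $\{u_w,\ |w|\leq 2\}$ in $\mathcal B^{++}$, the contraction principle gives a unique small $v(u)\in\mathcal B^{-+}$ such that $\phi_{21}\circ(u+v(u))$ has no $\mathcal B^{-+}$ component. Let $o(u)$ be its $\mathcal B^{--}$ component. The maps $v$ and $o$ are holomorphic. If $u'\in\mathcal B^{++}$ is near $u_{w^0}$, then
$$\phi_{10}\circ u'\in\mathcal B^{++}\oplus\mathcal B^{-+},\qquad\phi_{21}\circ\phi_{10}\circ u'=\phi_{20}\circ u'\in\mathcal B^{++}\oplus\mathcal B^{+-}.$$
Thus $o$ vanishes at the $\mathcal B^{++}$ component of $\phi_{10}\circ u'$. These components fill an open set, so $o=0$ on $\mathcal U$.

Consequently $u_w+v(u_w)$ extends holomorphically to $|z_2|\leq5$, and its image by $\phi_{21}$ extends to $|z_1|\leq5$. Composing with $\phi_1^{-1}$ and $\phi_2^{-1}$, we get two holomorphic maps of $(z,w)$ which agree on the overlap. They define a map from the interior of $K_1\cup K_2$ to our manifold, which tends to the identity. Its inverse is a $J$-holomorphic chart $f$ near the shell $\{3\leq|z|\leq4,\ |w|\leq1\}$.

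\emph{Step 2: extension.} Let $\chi(w)\geq0$ be smooth, zero near $0$, and equal to $20$ for $|w|\geq\frac12$. Put $\psi=\tau-\chi(w)$ and
$$P_c=\{\psi\geq c,\ |z|\leq4,\ |w|\leq1\},\qquad P=\bigcup_{c>0}P_c .$$
The sets $P_c$ are compact, lie in $\{|w|<\frac12\}$, and are empty for large $c$. Near the origin $P=\{\tau>0\}$. The complex Hessian of $\psi$ has two positive eigenvalues, and $\psi$ increases with $|z|$ on the shell. So we can lower $c$ as in Hartogs' theorem: if $f$ has been extended to $\{\psi>c\}$, the local extensions given by (AG) agree with one another and with $f$ on the shell, and extend $f$ to a neighbourhood of $P_c$. Thus $f$ extends to $P$. So does the inverse of $df_1\wedge\dots\wedge df_n$, a section of the anticanonical bundle.

\emph{Step 3: regularity.} Let $s$ be a holomorphic section over $P$ of a Hermitian holomorphic bundle with bounded curvature. Then $\log|s|+C(|z|^2+|w|^2)$ is strictly plurisubharmonic. If $c$ is a regular value of $\psi$, the Levi form of $\{\psi=c\}$ has a positive eigenvalue, so every point of $P_c\cap\{|z|<4\}$ is the centre of a holomorphic disc contained in $P_c$. The maximum over $P_c$ is therefore attained on $|z|=4$, and $s$ is bounded on $P$.

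We apply this to the inverse Jacobian and to the $4$-jet of $f$. The bundle of holomorphic $4$-jets, its $\bar\partial$-operator and its inclusion in the bundle of real $4$-jets are expressed by finitely many derivatives of $J$. For $\ell$ large, the induced metric has bounded curvature. Hence $f$ has bounded derivatives up to order $4$, and its Jacobian is bounded below.
\end{proof}

\subsection{Extension of the metric}
We fix $\ell$ as above, for $n=2m+1$.

\begin{prop}\label{ext}
Let $V=\{\tau\geq0\}$ be a manifold with boundary, quaternionic-K\"ahler in the interior. Assume that $g$, $Q$ and $\tau$ are smooth in the interior and $C^{\ell+1}$ up to the boundary, and that $\Delta_A\tau>0$ for some line $A$ tangent to $\partial V$ at $p$. Then a neighbourhood of $p$ in $V$ embeds in a quaternionic-K\"ahler manifold $V'$ without boundary, and all instantons on the interior of $V$ extend to a fixed neighbourhood of $p$ in $V'$.
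\end{prop}

\begin{proof}
For every $I$, the Hermitian form of Lemma \ref{levi} has positive trace on $A$. So the Levi form of $\tau\circ\pi$ has two positive eigenvalues along the fibre $L=\pi^{-1}(p)$. Cover $L$ by the charts of Proposition \ref{chart}. By Levi's theorem the transition maps extend across the boundary, and after shrinking they define a complex manifold $\mathcal Z'$ which contains a neighbourhood of $L$ in $\mathcal Z$. The real structure and the horizontal distribution extend for the same reason.

The formulas which describe the normal bundle of a fibre and the bracket of horizontal vectors in terms of $(g,Q)$ hold at $p$ by continuity. So $L$ has normal bundle $\mathcal O(1)^{2m}$, and the distribution is contact and transverse along $L$. The real deformations of $L$ form a $4m$-manifold $V'$, in which a neighbourhood of $p$ embeds by $x\mapsto\pi^{-1}(x)$. The inverse twistor construction gives on $V'$ a quaternionic-K\"ahler metric which extends $g$, and is thus positive near $p$.

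We may now replace $V$ by a smaller contractible one-sided neighbourhood with smooth boundary, which passes through $p$ and satisfies the same hypothesis. Replacing $\tau$ by $e^{C\tau}-1$, we get three positive eigenvalues for the complex Hessian along $L$. Let $Y$ be the part of $\mathcal Z'$ over $\{\tau>0\}$. Cover $L$ by finitely many sets $D_i'\Subset D_i$, with $D_i$ as in (AG). If $d\xi$ is an instanton, we can write $(\pi^*\xi)^{0,1}=\bar\partial u_i$ on $D_i\cap Y$. The holomorphic functions $u_i-u_j$ extend to a neighbourhood of $\overline{D_i'}\cap\overline{D_j'}\cap\overline Y$ which does not depend on $\xi$. They define a cocycle on a fixed neighbourhood of $L$, and Lemma \ref{ward} gives the extension.
\end{proof}

\section{Construction of the filling}

Let $U$ be as in Theorem \ref{thm2}, and let $\tau$ be the signed distance to $\partial U$, positive in $U$. Strict concavity means that $\nabla^2\tau$ is positive on $T\partial U$. Choose $\eps_0$ such that on $\{|\tau|\leq10\eps_0\}$ the function $\tau$ is smooth, its level sets have this same property, and the injectivity radius exceeds $10\eps_0$. Put
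$$V_0=\{-5\eps_0<\tau<0\},\qquad V_1=\{-2\eps_0<\tau<0\}.$$
If we continued the metric alone, points of $V_1$ with isometric neighbourhoods would be identified. We prevent this by marking them with instantons.

\subsection{Marking the boundary}

\begin{lm}\label{pole}
For each $p\in\partial U$ there is an instanton $F_p$ on $V_0$ which extends analytically across every point of $\partial U$ except $p$.
\end{lm}

\begin{proof}
We use the cohomology classes of Andreotti and Norguet \cite{AN66}. By Lemma \ref{levi}, the level sets of $\tau$ in $\mathcal Z$ have signature $(2m-1,1)$. Near a point of $\pi^{-1}(p)$, take holomorphic coordinates with
$$\tau=\re w-|z_1|^2+|z_2|^2+\dots+|z_{2m}|^2+O(|w|^2+|w||z|+|z|^3).$$
On $Y=\{w=z_1=0\}$, the function $\tau$ is positive except at the origin. The forms
$$\alpha_k=\frac{\bar w^k\,d\bar z_1-\bar z_1\,d(\bar w^k)}{(|w|^{2k}+|z_1|^2)^2}\,,\qquad k\geq1,$$
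are $\bar\partial$-closed outside $Y$. Let $\chi$ be a cut-off function equal to $1$ near the origin. For small $\eps$, the forms $\bar\partial\chi\wedge\alpha_k$ are smooth and closed on the closure of $D=\{-6\eps_0<\tau<\eps\}\subset\mathcal Z$. Since $2m-1\geq3$, (H) applies to $D$. So there are a nonzero finite combination $\alpha=\sum c_k\alpha_k$ and a smooth form $\alpha'$ on $D$ such that $\chi\alpha-\alpha'$ is closed on $D\setminus Y$. By Lemma \ref{ward}, it defines an instanton $F_p$ on a neighbourhood of $V_0\cup(\partial U\setminus\{p\})$.

If $F_p$ extended across $p$, then near the origin, on the side $\tau<0$, the form $\alpha$ would be the sum of a $\bar\partial$-exact form and a bounded form. For a small fixed $a$, consider the discs
$$\mathcal D_s=\{w=-s,\ |z_1|\leq a,\ z_2=\dots=z_{2m}=0\}.$$
They lie in $\{\tau<0\}$ for small $s>0$, and so does $\partial\mathcal D_0$. By Stokes' formula, $\int_{\mathcal D_s}\alpha\wedge dz_1$ would be bounded as $s\to0$. But this integral is $2\pi i\sum c_k(-s)^{-k}+O(1)$.
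\end{proof}

\begin{lm}\label{rigid}
An isometry between open subsets of $V_1$ which preserves every $F_p$ is the identity.
\end{lm}

\begin{proof}
Suppose that such an isometry $\gamma$ sends $x$ to $x'\neq x$, with for instance $|\tau(x)|\leq|\tau(x')|$. By analyticity it extends to $B(x,3\eps_0)$. Let $p$ be the point of $\partial U$ nearest to $x$. Then $\gamma^*F_p=F_p$ on $B(x,|\tau(x)|)$. The point $\gamma(p)$ is at distance $|\tau(x)|$ from $x'$, so it lies in $V_0\cup\partial U$, and it differs from $p$ since $x'\neq x$. Thus $F_p$ is analytic near $\gamma(p)$, and $\gamma^*F_p$ extends $F_p$ across $p$, a contradiction.
\end{proof}

\subsection{Maximal continuation}
Consider connected quaternionic-K\"ahler manifolds equipped with a family of instantons indexed by $p\in\partial U$. An isomorphism must preserve $g$, $Q$ and each instanton. We call such a manifold a \emph{chart} if it is joined to $(V_0,(F_p))$ by a finite chain in which consecutive members have isomorphic nonempty open subsets. Let $\Mh$ be the set of isomorphism classes of germs of charts at their points, with the quotient topology.

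\begin{prop}\label{cont}
The space $\Mh$ is a connected quaternionic-K\"ahler orbifold. It contains $V_1$ as an open subset and $\{-\eps_0\leq\tau<0\}$ as a closed subset.
\end{prop}

\begin{proof}
By analyticity, a germ of isomorphism between charts extends to any ball whose radius is smaller than both injectivity radii. So if $x_i\to x$ and $x_i'\to x'$ in two charts, and the germs at $x_i$ and $x_i'$ are isomorphic, then the germs at $x$ and $x'$ are isomorphic. This shows that $\Mh$ is Hausdorff.

Suppose that nontrivial local automorphisms of a chart converge to the identity. They depend smoothly on their $1$-jets at one point, so after normalization a subsequence gives a nonzero local Killing field which preserves all the instantons. Such a field can be continued along any path \cite{Nom60}, in particular up to $V_1$. This contradicts Lemma \ref{rigid}. Therefore the automorphism group $\Gamma_x$ of a germ is finite, and every isomorphism between germs at points close to $x$ comes from $\Gamma_x$. So $\Mh$ is locally the quotient of a ball by $\Gamma_x$.

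Lemma \ref{rigid} says that $V_1$ embeds in $\Mh$. If a sequence of $V_1$ tending to $p\in\partial U$ converged in $\Mh$, the first remark would extend $F_p$ across $p$. This gives the last assertion.
\end{proof}

We can now glue $U$ back, and define
$$M=\Mh\cup U,\qquad M_0=\Mh\setminus\{-\eps_0<\tau<0\}.$$
These are connected orbifolds. The boundary of $M_0$ is the compact hypersurface $\Sigma=\{\tau=-\eps_0\}$, on which $\mathcal H>0$. In what follows, geodesics and local computations on orbifolds are understood in charts.

\section{Pseudoconvexity}

For $x\in\Mh$, let $\delta(x)$ be the supremum of the radii of compact balls centred at $x$. This section is devoted to the following form of Oka's lemma.

\begin{prop}\label{oka}
Let $\frac12<\theta<1$. There are functions $r>0$ and $\varphi$ on $\Mh$, and constants $0<\kappa<4/\theta^2$, $\lambda\geq2$ and $C$, such that:
\begin{itemize}
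\item[(a)] $r$ is $1$-Lipschitz, $r\leq\min(1,\delta)$, $|\nabla^jW|\leq r^{-j-2}$ for $j\leq2$, and $0\leq\varphi+\log r\leq1$;
\item[(b)] $\varphi$ is locally semiconvex, and at almost every point, for every line $A$,
\begin{equation}\label{psh}
\Delta_A\varphi+\lambda|\nabla_A\varphi|^2\geq-\kappa-Ce^{-2\theta\varphi}\tr_A\check W .
\end{equation}
\end{itemize}
\end{prop}

It is essential that the error term in (\ref{psh}) involves $W$ only at the given point and in the direction of $A$. To obtain this we use a radius which controls many derivatives of $W$ and is slightly smaller than the scale invariant one.

\subsection{The curvature radius}
Choose $\theta=\theta_1<\theta_2<\dots<(1+\theta)/2$ and put $p_i=i\theta_i$. Then
\begin{equation}\label{expo}
p_{i+j}>p_i+p_j,\qquad p_{i+1}<\theta+i\quad(i\geq1),\qquad p_{i+2}<1+\theta+i\quad(i\geq0).
\end{equation}
Fix $k$ so large that $k-p_{k+2}\geq\ell+3$. For a small $s_0>0$, put
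$$G(x,s)=\frac s{s_0}+\sum_{j=0}^ks^{2p_{j+2}}|\nabla^jW|^2(x),\qquad\dot G=s\,\partial_sG .$$
The equation $G(x,r_W(x))=1$ defines a smooth function $0<r_W\leq s_0$. Below, the constants $C$ do not depend on $s_0$, and $o(1)$ tends to $0$ with $s_0$, uniformly on $\Mh$. For a line $A$ at $x$ and $s\leq r_W(x)$, put
$$\alpha_j=s^{p_{j+1}}n_j(A),\qquad\beta^2=\sum_{j=0}^ks^{2p_{j+2}}|\nabla_A\nabla^jW|^2 .$$

\begin{lm}\label{G}
One has $\alpha_j\leq C(\alpha_0+\beta)$ for $j\leq k$, and $|\nabla_AG|\leq C\beta$. If $\psi$ is smooth near $x$ with $\psi(x)=s$, then at $x$
\begin{equation}\label{G1}
\Delta_A\big(G(\cdot,\psi)\big)\geq\dot G\,\Big(\Delta_A\log\psi-\frac4\theta\Big)+\beta^2-\alpha_0^2-C|\nabla_A\log\psi|^2 .
\end{equation}
In particular,
\begin{equation}\label{G2}
\Delta_Ar_W\leq\frac4\theta\,r_W+r_W^{1+2\theta}\,n_0(A)^2+C\,\frac{|\nabla_Ar_W|^2}{r_W}\,.
\end{equation}
\end{lm}

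\begin{proof}
The numbers $w_j=s^{p_{j+2}}|\nabla^jW|$ are at most $1$. The bound on $\alpha_j$ follows by induction from (\ref{d2}) and (\ref{expo}). Clearly $|\nabla_AG|+|\nabla_A\dot G|\leq C\beta$, and $\dot G$ and $s\partial_s\dot G$ are bounded. Since $p_{j+2}>p_{i+1}+p_{j-i+1}$, (\ref{d1}) gives for fixed $s$
$$\Delta_AG\geq2\beta^2-8\sum_j(j+2)w_j^2-o(1)(\alpha_0^2+\beta^2),$$
and $8\sum(j+2)w_j^2\leq\frac4\theta\dot G$. The chain rule gives (\ref{G1}), the cross term being at most $\frac12\beta^2+C|\nabla_A\log\psi|^2$. For $\psi=r_W$, the left side vanishes and $\dot G\geq G=1$, whence (\ref{G2}).
\end{proof}

\subsection{The distance to the boundary}
We define
$$r(x)=\min\Big(\delta(x),\ \inf_y\big(r_W(y)+\dist(x,y)\big)\Big).$$
This function is positive, $1$-Lipschitz and at most $r_W$. Fix $x$ and put $r_0=r(x)$. By the Hopf--Rinow argument, there is a unit speed geodesic $\gamma$ from $x$ of one of two kinds:
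\begin{itemize}
\item[(I)] $\gamma$ is defined on $[0,d]$, with $0\leq d<r_0$, and $r_W(\gamma(d))=r_0-d$;
\item[(II)] $\gamma$ is defined on $[0,d[$, with $d=r_0$, and has no limit in $\Mh$.
\end{itemize}
In both cases $r(\gamma(s))=r_0-s$.

It follows that $r$ is locally semiconcave. Indeed, let $\eps$ be small, locally uniformly in $x$. If $d>\eps$, the function $r(\gamma(\eps))+\dist(\cdot,\gamma(\eps))$ touches $r$ from above at $x$. Otherwise so does $x'\mapsto d+r_W(\exp_{x'}(d\,v))$, where $v$ is a unit vector field extending $\dot\gamma(0)$. These functions have locally bounded Hessians.

\begin{lm}\label{touch}
If $\psi\leq r$ is smooth near $x$ and $\psi(x)=r_0$, then at $x$, with $\alpha_0$ and $\beta$ computed for $s=r_0$,
$$\Delta_A\log\psi\leq\frac4\theta+C\alpha_0^2+o(1)\beta^2+C|\nabla_A\log\psi|^2 .$$
\end{lm}

\begin{proof}
If $d=0$, then $\psi$ touches $r_W$ from below and we use (\ref{G2}). Assume $d>0$. Then $\nabla\psi(x)=-\dot\gamma(0)$ and $\nabla^2\psi(\dot\gamma,\dot\gamma)\leq0$.

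\emph{Step 1: reduction to a distance function.} Subtracting a small multiple of $\dist(x,\cdot)^2$, we may assume $\nabla^2\psi(\dot\gamma,\dot\gamma)<0$. Take a hypersurface through $x$ tangent to the kernel of $\nabla^2\psi(\dot\gamma,\cdot)$. Solve $|\nabla\tau|=1$, with $\tau=\psi$ on this hypersurface and $\nabla\tau(x)=\nabla\psi(x)$. Then $\nabla^2\tau\geq\nabla^2\psi$ at $x$. On the side into which $\gamma$ points, $\tau\leq r$ with equality along $\gamma$, because $r$ is $1$-Lipschitz. It is enough to prove the inequality for $\tau$ at $\gamma(s)$ and to let $s\to0$. We may thus assume that $\psi=\tau$ satisfies $|\nabla\tau|=1$.

\emph{Step 2: curvature along the normal geodesics.} Let $S$ be a small neighbourhood of $x$ in $\{\tau=r_0\}$. As $r\geq r_0$ on $S$, the geodesics $E(q,s)=\exp_q(-s\nabla\tau)$, $q\in S$, exist for $s<r_0$, and $r_W\geq r_0-s$ along them. So $|\nabla^kW|\leq(r_0-s)^{-p_{k+2}}$. For $j\leq\ell+2$, expand $\nabla^jW$ along such a geodesic by Taylor's formula in a parallel frame. By the choice of $k$, the remainder is at most
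$$C\int_0^s(s-u)^{k-j-1}(r_0-u)^{-p_{k+2}}\,du\leq C .$$
Thus $\nabla^jW$ is bounded on the image of $E$ for $j\leq\ell+2$. Along $\gamma$, with $A_s$ the parallel transport of $A$, the same expansion gives
$$|W|\leq C+\sum_{i<k}r_0^{\,i-p_{i+2}},\qquad n_0(A_s)\leq C\sum_{i<k}r_0^{\,i}\,n_i(A).$$
By (\ref{expo}) and Lemma \ref{G}, we obtain along $\gamma$
\begin{equation}\label{transport}
|W|\leq Cr_0^{-1-\theta},\qquad r_0^\theta\,n_0(A_s)\leq C\alpha_0+o(1)\beta .
\end{equation}

In an adapted frame parallel along the geodesics, the pulled back coframe and connection form satisfy the Jacobi equation, a linear differential equation in $s$ whose coefficients are the components of $R$. Differentiating it in $q$ and $s$, we see by induction that they have bounded derivatives up to order $\ell+2$. They extend to $S\times[0,r_0]$ with class $C^{\ell+1}$.

Since $r(\gamma(s))=r_0-s$, the geodesic $\gamma$ minimizes the distance to $S$. Its index form is therefore nonnegative on $[0,d]$. Replacing $S$ by $\{\tau=r_0+\eps\dist(x,\cdot)^2\}$ makes it positive definite and changes $\nabla^2\tau(x)$ by $O(\eps)$. So we may assume that there is no focal point on $[0,d]$. The function $\tau=r_0-s$ is then defined near the whole of $\gamma$ for the pulled back metric, and $\tau\leq r$.

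\emph{Step 3: the endpoint.} In case (I), $\tau$ touches $r_W$ from below at $\gamma(d)$. In case (II), we claim that $\Delta_{A'}\tau\leq0$ at $(x,r_0)$ for every line $A'$ tangent to $S\times\{r_0\}$. Indeed, $S\times\,]0,r_0[$ with the pulled back instantons is a chart. If the claim failed, Proposition \ref{ext} would give a chart containing $(x,r_0)$, and $\gamma$ would have a limit in $\Mh$.

\emph{Step 4: comparison.} The Riccati equation gives, for any vector field $Y$ along $\gamma$,
\begin{equation}\label{ric}
\nabla^2\tau(Y,Y)(0)\leq\nabla^2\tau(Y,Y)(d)+\int_0^d|Y'|^2+\langle R_{Y,\dot\gamma}Y,\dot\gamma\rangle\,ds .
\end{equation}
Let $A=\HH e$ with $|e|=1$. Extend $e$ and the $I_a$ by parallel transport, and write $e=e^\perp+e^\top$ with $e^\top\in\HH\dot\gamma$ and $e^\perp\perp\HH\dot\gamma$. Note that $|e^\top|=|\nabla_A\tau|$. Put
$$Y=e^\perp+\frac{r_0-s}{r_0}\,e^\top$$
and sum (\ref{ric}) over the four fields $I_aY$. By (\ref{contr}), the integrals contribute at most $4d+C|e^\top|^2/r_0$.

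In case (II), $Y(d)=e^\perp$ and the endpoint terms have a nonpositive sum. In case (I), put $s_1=r_0-d$. By (\ref{G2}), their sum is at most
$$\frac4\theta\,s_1+s_1^{1+2\theta}\,|Y|^2\,n_0(\HH Y)^2+C\,\frac{s_1|e^\top|^2}{r_0^2}\,.$$
Here $|Y|\,n_0(\HH Y)\leq C\,n_0(A_d)+C|W||e^\top|$. Using (\ref{transport}) and $s_1\leq r_0$, we find in both cases
$$\Delta_A\tau\leq r_0\Big(\frac4\theta+C\alpha_0^2+o(1)\beta^2\Big)+C\,\frac{|\nabla_A\tau|^2}{r_0}\,,$$
which gives the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{oka}}
It remains to absorb the term $o(1)\beta^2$. For a small $\eta>0$, put
$$\Gamma(x,s)=-\log s+\eta\,G(x,s),\qquad\varphi(x)=\Gamma(x,r(x)).$$
Property (a) is clear. For $s\leq r_W(x)$ we have $s\partial_s\Gamma=-1+\eta\dot G\leq-\frac12$. So $\varphi$ is locally semiconvex, and a smooth function $\phi$ which touches $\varphi$ from above at $x$ can be written $\Gamma(\cdot,\psi)$, with $\psi$ as in Lemma \ref{touch}. That lemma and (\ref{G1}) give
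$$\Delta_A\phi\geq-\frac4\theta-C\alpha_0^2+(\eta-o(1))\beta^2-C|\nabla_A\log\psi|^2 .$$
Moreover $|\nabla_A\log\psi|\leq2|\nabla_A\phi|+C\eta\beta$. The coefficient of $\beta^2$ becomes $\eta-C\eta^2-o(1)$, which is positive if we choose first $\eta$, then $s_0$, small enough. Finally
$$\alpha_0^2\leq Cs_0^{2\theta}+Ce^{-2\theta\varphi}\tr_A\check W .$$
So $\phi$ satisfies (\ref{psh}) at $x$, with $\kappa=4/\theta+Cs_0^{2\theta}<4/\theta^2$. By Alexandrov's theorem, $\varphi$ is twice differentiable almost everywhere, and (b) follows. \qed

\section{Volume and singular set}

\subsection{Exhaustion by smooth domains}
Fix $\theta$, $r$ and $\varphi$ as in Proposition \ref{oka}. Let $\zeta$ be a smooth function on $M_0$, equal to $1$ on $\Sigma$, whose support is a thin collar $K_0$. Put $t_0=2+\max_{K_0}\varphi$.

\begin{lm}\label{smooth}
There is a constant $C_1>0$ with the following property. Let $K\supset K_0$ be compact and connected in $M_0$, and $t_1>2+\max_K\varphi$. There is a smooth function $\tilde\varphi\geq\varphi-1$ on an open neighbourhood of $K$ in $M_0$, with $\tilde\varphi\leq\varphi+1$ on $K$, such that $\Omega_t=\{\tilde\varphi\leq t\}$ is compact for $t\leq t_1$. If $t\in[t_0,t_1]$ is a regular value, then on $\{\tilde\varphi=t\}$
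\begin{equation}\label{mean}
|\nabla\tilde\varphi|\,\mathcal H\geq-\frac{4(m-1)}{\theta^2}\,T_{c(t)}(\nu,\nu),\qquad c(t)=C_1e^{-2\theta t}.
\end{equation}
\end{lm}

\begin{proof}
The function $u=e^{\lambda\varphi}\geq1$ satisfies almost everywhere
\begin{equation}\label{u}
\Delta_Au\geq-\lambda\kappa\,u-\lambda C\,u^{1-2\theta/\lambda}\tr_A\check W,
\end{equation}
and the right side is decreasing in $u$. We will make $u$ proper and smooth at the cost of a small increase of $\kappa$. We use the Riemannian convolution $u_\eps(x)=\int u(\exp_x\eps v)\,\chi(|v|)\,dv$ of Greene and Wu \cite{GW79}.

Let $\Omega$ be the component of $M_0\cap\{r>e^{-t_1-3}\}$ which contains $K$. Since $\delta$ is bounded below on $\Omega$, bounded sets for the path distance of $\Omega$ are relatively compact in $M_0$. Take the path distance to $\Sigma$, extended by $0$ outside $M_0$, and convolve it at a fixed small scale. By the curvature bounds in (a), we get on $\Omega'=\Omega\cap\{r>e^{-t_1-2}\}$ a function $\vartheta\geq0$ with bounded Hessian. For small $a>0$, the function $u+a\vartheta$ satisfies (\ref{u}) with a slightly larger $\kappa$, and its sublevel set of height $e^{\lambda(t_1+1)}$ in $\Omega'$ is compact. We rename it $u$.

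Near this compact set, $u_\eps$ satisfies (\ref{u}) up to an error which tends to $0$ with $\eps$. To see it, compute at $x$ in a frame which is parallel along the geodesics from $x$. The differential at $x$ of $x'\mapsto\exp_{x'}\eps v$ is the parallel transport up to $O(\eps^2)$, and its second covariant derivative is $O(\eps)$. By semiconvexity and Fatou's lemma, $\Delta_Au_\eps(x)$ is at least the average of $\Delta_{A'}u$ over the transported lines $A'$, minus $C\eps$, minus $C\eps^2$ times the average of $|\nabla^2u|$. This last average is $O(1/\eps)$, since $u$ is Lipschitz and semiconvex.

We take $\tilde\varphi=\lambda^{-1}\log u_\eps$ on $\{u<e^{\lambda(t_1+1)}\}$. Summing (\ref{u}) over $m-1$ orthogonal lines in $(\HH\nu)^\perp$ gives (\ref{mean}).
\end{proof}

Let $t$ be such a regular value and $c\geq c(t)$. For $f$ locally constant on $\partial\Omega_t$, put
$$B(f)=\int_{\{\tilde\varphi=t\}}\frac{T_c(\nabla f,\nabla f)}{|\nabla\tilde\varphi|}\,.$$
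Since $\mathcal H>0$ on $\Sigma$, Lemma \ref{reilly} and (\ref{mean}) give
\begin{equation}\label{key}
\int_{\Omega_t}|\nabla f|^2\leq\frac1{2\theta^2}\,B(f)+\int_{\Omega_t}\frac{(\dv T_c\nabla f)^2}{\omega_c}\,.
\end{equation}
The point is that $B(f)$ is also the boundary term in Hadamard's formula for the variation of the energy with respect to $t$.

\subsection{Capacity and volume}

\begin{prop}\label{cap}
Let $b=2\theta^2$. For small $\eps$, there is a Lipschitz function $0\leq\chi_\eps\leq1$ on $M_0$, equal to $1$ on $\Sigma$, with compact support in $\{r>\eps\}$, such that
$$\int|\nabla\chi_\eps|^2\leq C\eps^b .$$
Moreover $\int_{M_0}(1+|W|^2)<\infty$.
\end{prop}

\begin{proof}
Apply Lemma \ref{smooth} with $K=K_0$ and $t_1=-\log\eps-2$. Let $\mathcal E(t)$ be the minimum of $\int_{\Omega_t}T_{c(t)}(\nabla h,\nabla h)$ among the functions with $h=0$ on $\Sigma$ and $h=1$ on $\{\tilde\varphi=t\}$, and let $h_t$ be the minimizer. The function $\mathcal E$ is nonincreasing, and the test function $1-\zeta$ bounds $\mathcal E(t_0)$ independently of $\eps$. At a regular value, Hadamard's formula and (\ref{key}) give
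$$\mathcal E'(t)=-B(h_t)-2\theta\,c(t)\int_{\Omega_t}T(\check W)(\nabla h_t,\nabla h_t)\leq-2\theta^2\,\mathcal E(t).$$
By Sard's theorem and monotonicity, $\mathcal E(t)\leq Ce^{-bt}$. We take $\chi_\eps=1-h_t$, extended by $0$, for a regular value $t\in[t_1-1,t_1]$.

For the second assertion, fix $c=c(t_0)$ and write $T=T_c$ and $\omega=\omega_c$. Let $0\leq\xi\leq1$ be smooth, with compact support disjoint from $K_0$, and put $\mathcal V=\int\xi\omega$. Apply Lemma \ref{smooth} with $K$ containing this support and $t_1$ large. For $t\in[t_1/2,t_1]$, solve on $\Omega_t$
$$\dv T\nabla f=-\xi\omega,\qquad\dv T\nabla h=0,$$
with $f=0$ on $\partial\Omega_t$, and with the same boundary values as before for $h$. The $T$-energy of $f$ is nondecreasing in $t$, with derivative $B(f)$ at regular values. It equals $\int\xi\omega f$, so it is bounded independently of $t_1$, by the Poincar\'e inequality on a fixed domain containing $\Sigma$ and the support of $\xi$. The $T$-energy of $h$ is bounded and nonincreasing, with derivative $-B(h)$. We can therefore choose regular values $t$ such that $B(f)+B(h)\to0$ as $t_1\to\infty$.

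By (\ref{key}), $h\to0$ in $W^{1,2}$ near the support of $\xi$, and $\limsup\int|\nabla f|^2\leq\mathcal V$. Since $1-h-\zeta$ vanishes on $\partial\Omega_t$ and $\int T(\nabla f,\nabla h)=0$, we have
$$\int\xi\omega\,(1-h)=-\int T(\nabla f,\nabla\zeta)\leq C\|\nabla f\|_{L^2},$$
where $C$ depends only on $\zeta$. In the limit $\mathcal V\leq C\sqrt{\mathcal V}$. As $\xi$ is arbitrary, $\omega\geq1+c|W|^2$ is integrable.
\end{proof}

We extend $\chi_\eps$ by $1$ to $M$. Since $M$ is connected, $\chi_\eps\to1$ in $W^{1,2}_{loc}$. The exponent $b$ can be taken arbitrarily close to $2$.

\begin{cor}\label{cover}
A connected orbifold covering of $M$ which has a section over $U$ is trivial.
\end{cor}

\begin{proof}
Let $Y$ be the component over $\Mh$ which is adjacent to the section. It contains a copy of $V_1$. The properties in Proposition \ref{oka} pull back to $Y$, and they are all that we used. So Proposition \ref{cap} holds on $Y$ minus this copy of $\{-\eps_0<\tau<0\}$. The volume being finite, $Y$ has finite degree. If there were another component over $V_1$, the functions $\chi_\eps$ would vanish on it near $\tau=0$ and tend to $1$ locally, while their energy tends to $0$. This is impossible, so $Y$ has degree one.
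\end{proof}

\subsection{The Ricci bound}
Let $d=4m$. We give $\Mb$ the Riemannian measure of $M$. We use the characterization of $RCD(-\Lambda,d)$ spaces by four properties, see \cite{AGS15,EKS15} and \cite[section 2]{HS25}: the volume of balls grows at most like $e^{CR^2}$; the Sobolev space $W^{1,2}$ is a Hilbert space; a Sobolev function with $|\nabla f|\leq1$ has a $1$-Lipschitz representative; and
\begin{equation}\label{BE}
\frac12\int|\nabla f|^2\Delta\phi\geq\int\phi\,\Big(\frac{(\Delta f)^2}d+\langle\nabla f,\nabla\Delta f\rangle-\Lambda|\nabla f|^2\Big)
\end{equation}
for $f$ and $\phi$ in the domain of $\Delta$, with $\Delta f\in W^{1,2}$, $\phi\geq0$, and $\phi$ and $\Delta\phi$ bounded.

\begin{prop}\label{rcd}
The space $\Mb$ is $RCD(-\Lambda,d)$.
\end{prop}

\begin{proof}
The volume growth is at most exponential, by Proposition \ref{cap} on $M_0$ and by comparison on $U$. Take $b>3/2$. Let $\chi$ be the product of $\chi_\eps$ and of a cut-off function on $U$ with gradient at most $1/R$. These functions have compact support in $M$, and $\chi f\to f$ in $W^{1,2}(M)$ for bounded $f\in W^{1,2}(M)$, as $\eps\to0$ and $R\to\infty$. So $C_c^\infty(M)$ is dense in $W^{1,2}(M)$, and this Hilbert space is the Sobolev space of $\Mb$. The third property holds because the distance is the length distance of $M$.

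By density, it is enough to prove (\ref{BE}) for $f=(\Lambda+1-\Delta)^{-1}f_0$ with $f_0\in C_c^\infty(M)$. Such an $f$ is smooth and bounded, and $|\nabla f|\leq C/r$ on $M_0$ by the interior gradient estimate. The Bochner and Kato inequalities give $\Delta|\nabla f|\geq|\nabla f|-|\nabla f_0|$. Thus $v=(|\nabla f|-\sup|\nabla f_0|)_+$ is in $L^2$ and satisfies $\Delta v\geq v$ weakly. Testing with $\chi^2v(1+v)^{-1/2}$, we get
$$\int\chi^2\frac{v^2}{\sqrt{1+v}}\leq2\int|\nabla\chi|^2\frac{v^2}{\sqrt{1+v}}\leq C\eps^{b-3/2}+\frac C{R^2}\,.$$
So $v=0$ and $|\nabla f|$ is bounded. We now test the formula
$$\tfrac12\Delta|\nabla f|^2=|\nabla^2f|^2+\langle\nabla f,\nabla\Delta f\rangle-\Lambda|\nabla f|^2$$
with $\chi^2$. This gives $\nabla^2f\in L^2$, hence $|\nabla f|^2\in W^{1,2}$. Testing it with $\chi\phi$ and passing to the limit gives (\ref{BE}).
\end{proof}

\subsection{Dimension of the singular set}

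\begin{prop}\label{dim}
The space $\Mb$ satisfies the volume condition of Definition \ref{space}, and $\Mb\setminus M$ has Hausdorff dimension at most $d-4$.
\end{prop}

\begin{proof}
By Proposition \ref{rcd}, $\Mb$ satisfies the Bishop--Gromov inequality, and on bounded sets the Poincar\'e and Sobolev inequalities \cite{Raj12,HK00}. The function $h=1-\chi_\eps$ vanishes on $U$, and equals $1$ on the $\eps$-neighbourhood of $\Mb\setminus M$. On a fixed large ball we thus have $\|h\|^2_{L^{2d/(d-2)}}\leq C\eps^b$. The volume of this neighbourhood in the ball is then at most $C\eps^{bd/(d-2)}$, which is $o(\eps^2)$ for $b$ close to $2$.

Let $p$ vary in a bounded subset of $\Mb\setminus M$. The mean of $h$ is $1$ on $B(p,\eps)$, and tends uniformly to $0$ on $B(p,1)$. We compare the means on consecutive dyadic balls by the Poincar\'e inequality, using $\operatorname{vol}B(p,s)\geq s^d/C$. This gives a radius $s=s(p)\in[\eps,C]$ such that
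$$s^{d-2}\leq C(\log\eps)^2\int_{B(p,s)}|\nabla h|^2 .$$
By Vitali's lemma, our subset is covered by balls $B(p_i,5s_i)$ with $\sum s_i^{d-2}\leq C\eps^b(\log\eps)^2$. For $0<b'<b$ we get
$$\sum s_i^{d-2-b'}\leq C\eps^{b-b'}(\log\eps)^2\longrightarrow0 .$$
It remains to let $b'$ and $b$ tend to $2$.
\end{proof}

\section{Uniqueness}

\subsection{Continuation of isometries}
Let $\overline{M'}$ be a complete quaternionic-K\"ahler space, and let $B$ be a small convex ball in a quaternionic-K\"ahler manifold of the same dimension. An \emph{isometric germ} from $B$ to $M'$ is a germ of map which lifts to an isometry into an orbifold chart.

\begin{lm}\label{mono}
Each connected component of the space of isometric germs from $B$ to $M'$ is the graph of a map, defined on an open subset of $B$ which contains almost every geodesic segment of $B$.
\end{lm}

\begin{proof}
Let $\delta'$ be the distance to $\overline{M'}\setminus M'$. Consider the geodesics $[0,1]\to M'$, possibly incomplete, whose initial velocity lies in a given compact set. One which enters $\{\delta'<\eps\}$ spends a time at least $\eps/C$ in $\{\delta'<2\eps\}$. The geodesic flow preserves the Liouville measure. So, by Definition \ref{space}, these geodesics form a set of measure $o(\eps)$.

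By analyticity, an isometric germ extends to a ball of radius $\min(\delta',1/C)$, where $\delta'$ is evaluated at its image. In particular it can be continued along a segment as long as the image geodesic exists.

Let $c:[0,1]\to B$ be a smooth path along which a germ has been continued. In coordinates, we can continue it along $c+a$ for $a$ in a small fixed ball. For $y\in B$, consider the segments from $c(s)+a$ to $y$, and their images in $M'$. For fixed $s$, the map which sends $(a,y)$ to the initial velocity of the image has bounded multiplicity and Jacobian bounded below. There are $O(1/\eps)$ values $s\in\eps\mathbb Z\cap[0,1]$. So, outside a set of $(a,y)$ of measure $o(1)$, all the corresponding images stay in $\{\delta'>C\eps\}$, for any fixed $C$. If $C$ is large, the germ can then be continued along all the segments, and the germ obtained at $y$ does not depend on $s$. Letting $\eps\to0$, this holds for almost every $(a,y)$.

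If $c$ is closed, the germs at $c(0)$ and $c(1)$ therefore coincide, so the component is a graph. The case of constant paths shows that its domain has full measure and contains almost every segment.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Propositions \ref{cap}, \ref{rcd} and \ref{dim} show that $\Mb$ is a complete quaternionic-K\"ahler space, that $M\setminus U$ has finite volume and square integrable curvature, and that (iii) holds. The fixed subspace of a nontrivial element of $Sp(m)Sp(1)$ is either quaternionic or of dimension at most $2m$. So the orbifold points of $M$ have codimension at least $4$, and (ii) follows.

Suppose that $U$ has infinite volume and is a domain in another space $\overline{M'}$. Let $\mathcal Y$ be the space of germs of isometries between the manifold parts of $M$ and $M'$ which are continuations of the identity of $U$. The maps of Lemma \ref{mono} are defined almost everywhere, so their restrictions to a smaller convex ball are exactly the maps attached to that ball. They form a locally constant sheaf. Hence $\mathcal Y$ is an open subset of full measure in a connected orbifold covering of $M$. By symmetry, it is also such a subset in a covering of $M'$.

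The first covering has degree one by Corollary \ref{cover}. So the complement of $U$ in $\mathcal Y$ has finite volume. Since $U\subset M'$ has infinite volume, the second covering has degree one too. Thus $\mathcal Y$ is the graph of a bijective local isometry between subsets of full measure of $M$ and $M'$. It is defined along almost every short segment, and so is its inverse. Both are therefore $1$-Lipschitz, and they extend to isometries of the completions. \qed

\subsection{Proof of Theorem \ref{thm1}}
The collar has an analytic expansion $g=\rho^{-2}g_{-2}+\rho^{-1}g_{-1}+\cdots$, with $g_{-2}=d\rho^2+\sum\eta_i^2$ and $g_{-1}|_H=g_H$; see \cite{Biq00} and \cite[section 3]{Duc06}. In a frame made of $\rho\partial_\rho$, $\rho R_i$ and $\sqrt\rho\,X$ with $X\in H$, it differs from the model (\ref{model}) by $O(\sqrt\rho)$, together with its derivatives. The second fundamental form of $\{\rho=a\}$, for the normal pointing to infinity, is therefore asymptotic to
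$$\frac1{\rho^2}\sum\eta_i^2+\frac1{2\rho}\,g_H,$$
which is positive definite. So for small $a$ the domain $U=\{0<\rho\leq a\}$ satisfies the hypotheses of Theorem \ref{thm2}, and it has infinite volume. This gives existence. Two spaces with conformal infinity $(N,H)$ both contain $U$ for $a$ small enough, so they are isometric. \qed

\subsection{Concluding remarks}
The hypothesis $m\geq2$ enters three times: a hypersurface must have tangent lines in Proposition \ref{ext}, we need $2m-1\geq3$ in Lemma \ref{pole}, and the Bochner formula has the factor $m-1$. This agrees with dimension $4$, where Biquard \cite{Biq02} found infinitely many obstructions to filling a nearly round $3$-sphere by a selfdual Einstein metric on the ball.

Theorem \ref{thm1} turns the existence of a smooth filling into a regularity question about a space canonically attached to $(N,H)$. We have not described the singularities beyond their dimension. In view of the theorem of Rossi, one may ask whether in dimension $8$ there are only finitely many points where $\Mb$ is not an orbifold, and whether their tangent cones are cones over $3$-Sasakian orbifolds.

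\begin{thebibliography}{AGS15}

\bibitem[AGS15]{AGS15} L. Ambrosio, N. Gigli and G. Savar\'e, \textit{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015), 339--404.

\bibitem[AG62]{AG62} A. Andreotti and H. Grauert, \textit{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962), 193--259.

\bibitem[AN66]{AN66} A. Andreotti and F. Norguet, \textit{Probl\`eme de Levi et convexit\'e holomorphe pour les classes de cohomologie}, Ann. Scuola Norm. Sup. Pisa 20 (1966), 197--241.

\bibitem[AS70]{AS70} A. Andreotti and Y.-T. Siu, \textit{Projective embedding of pseudoconcave spaces}, Ann. Scuola Norm. Sup. Pisa 24 (1970), 231--278.

\bibitem[Bes87]{Bes87} A. L. Besse, \textit{Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem[Biq00]{Biq00} O. Biquard, \textit{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

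\bibitem[Biq02]{Biq02} O. Biquard, \textit{M\'etriques autoduales sur la boule}, Invent. Math. 148 (2002), 545--607.

\bibitem[Cat94]{Cat94} D. Catlin, \textit{Sufficient conditions for the extension of CR structures}, J. Geom. Anal. 4 (1994), 467--538.

\bibitem[Cor92]{Cor92} K. Corlette, \textit{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992), 165--182.

\bibitem[CRT21]{CRT21} V. Cort\'es, M. R\"oser and D. Thung, \textit{Complete quaternionic K\"ahler manifolds with finite volume ends}, arXiv:2105.00727.

\bibitem[Duc06]{Duc06} D. Duchemin, \textit{Quaternionic contact structures in dimension $7$}, Ann. Inst. Fourier 56 (2006), 851--885.

\bibitem[Ele75]{Ele75} G. Elencwajg, \textit{Pseudo-convexit\'e locale dans les vari\'et\'es k\"ahl\'eriennes}, Ann. Inst. Fourier 25 (1975), no. 2, 295--314.

\bibitem[EKS15]{EKS15} M. Erbar, K. Kuwada and K.-T. Sturm, \textit{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015), 993--1071.

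\bibitem[FK72]{FK72} G. B. Folland and J. J. Kohn, \textit{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies 75, Princeton, 1972.

\bibitem[Gal91]{Gal91} K. Galicki, \textit{Multi-centre metrics with negative cosmological constant}, Class. Quantum Grav. 8 (1991), 1529--1543.

\bibitem[GR70]{GR70} H. Grauert and O. Riemenschneider, \textit{K\"ahlersche Mannigfaltigkeiten mit hyper-$q$-konvexem Rand}, in Problems in analysis, Princeton, 1970, 61--79.

\bibitem[GW79]{GW79} R. E. Greene and H. Wu, \textit{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 47--84.

\bibitem[HK00]{HK00} P. Haj{\l}asz and P. Koskela, \textit{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no. 688.

\bibitem[Hon18]{Hon18} S. Honda, \textit{Bakry--\'Emery conditions on almost smooth metric measure spaces}, Anal. Geom. Metr. Spaces 6 (2018), 129--145.

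\bibitem[HS25]{HS25} S. Honda and S. Sun, \textit{From almost smooth spaces to RCD spaces}, arXiv:2502.20998.

\bibitem[H\"or65]{Hor65} L. H\"ormander, \textit{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965), 89--152.

\bibitem[Iva12]{Iva12} S. Ivashkovich, \textit{Banach analytic sets and a non-linear version of the Levi extension theorem}, arXiv:1203.1433.

\bibitem[KLZ08]{KLZ08} S. Kong, P. Li and D. Zhou, \textit{Spectrum of the Laplacian on quaternionic K\"ahler manifolds}, J. Differential Geom. 78 (2008), 295--332.

\bibitem[LeB89]{LeB89} C. LeBrun, \textit{Quaternionic-K\"ahler manifolds and conformal geometry}, Math. Ann. 284 (1989), 353--376.

\bibitem[LeB91]{LeB91} C. LeBrun, \textit{On complete quaternionic-K\"ahler manifolds}, Duke Math. J. 63 (1991), 723--743.

\bibitem[Nom60]{Nom60} K. Nomizu, \textit{On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960), 105--120.

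\bibitem[Raj12]{Raj12} T. Rajala, \textit{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012), 477--494.

\bibitem[Ros65]{Ros65} H. Rossi, \textit{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 242--256.

\bibitem[Sal82]{Sal82} S. Salamon, \textit{Quaternionic K\"ahler manifolds}, Invent. Math. 67 (1982), 143--171.

\bibitem[Sal86]{Sal86} S. Salamon, \textit{Differential geometry of quaternionic manifolds}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 31--55.

\bibitem[Swa91]{Swa91} A. Swann, \textit{HyperK\"ahler and quaternionic K\"ahler geometry}, Math. Ann. 289 (1991), 421--450.

\end{thebibliography}
\end{document}
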